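\documentclass{amsart}
\title{Near-group fusion categories of Ree type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,enumerate}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{conv*}{Convention}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
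\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{abstract}
  A near-group fusion category has a group $G$ of simple currents and
  one further simple object $m$. For every odd $t\geq 3$ we construct
  one in which $G$ is cyclic of order $n=3t^2-4$ and $m$ occurs
  $n(n+3)$ times in $m\otimes m$. Hence there are near-group categories
  of type $G+k\abs{G}$ with $k$ arbitrarily large.
\end{abstract}

\maketitle

\section*{Introduction}
Liptrap~\cite{L} sorts fusion rules by \emph{simple current index} and
describes the fusion categories on the nilpotent rules of index $2$.
Without nilpotence, it is not even known which rules of index $2$ carry
a fusion category. The test case is the \emph{near-group} rules
$G+k\abs{G}$ \cite{Si,EG,I}. For $k=0$ the categories are those of
Tambara and Yamagami~\cite{TY}. For $k=1$ Radchenko and
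Wheeler~\cite{RW} recently found an infinite family. The only example
with $k>1$ we know in the literature is $\Z_3+6$ \cite{La,I}, and the
classifications for particular groups \cite{O,La,Sc,MY,SWY} all give
$k\leq 2$.

We show that $k$ is unbounded (Theorem~\ref{thm-main}). The categories
come from the symmetry of the $G_2$ root system that produces the Ree
groups. We use it to extend the $\W$-algebra of $G_2$, at a real
quadratic level, to a vertex operator algebra $A$. We prove that $A$ is
$C_2$-cofinite (Theorem~\ref{thm-C2}) and embeds in a lattice vertex
algebra $V$ of rank $2$ (Theorem~\ref{thm-embed}). The modules over $V$
in the category of $A$-modules form the near-group category.

The prototype for $A$ is Flohr's extension of the Virasoro
algebra~\cite{F}. Evans~\cite{E} constructs it by gluing, in the manner
of Creutzig and Gaiotto~\cite{CG}, and proves by computer that it is
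strongly rational for seven values of its parameter. For one value he
adjoins a simple module and obtains a category on $\Z_9+9$. That is the
closest earlier work. The twist, the proof of $C_2$-cofiniteness, and
the lattice embedding are what we add.

\section{Near-group fusion rules}

\begin{conv*}
  All categories and vertex algebras are over $\C$.
\end{conv*}

\begin{defn}
  Let $G$ be a finite group and $\ell\in\N$. The \emph{near-group rule}
  $G+\ell$ has elements $G\cup\{m\}$. Elements of $G$ fuse by the group
  law, and
  \begin{align*}
    g\ast m &= m\ast g = m, & m\ast m &= \sum_{g\in G} g+\ell m.
  \end{align*}
\end{defn}

\begin{mainthm}\label{thm-main}
  Let $t\geq 3$ be odd and $n=3t^2-4$. There is a spherical fusion
  category on the near-group rule $\Z_n+n(n+3)$.
\end{mainthm}

\begin{cor}
  There are pseudo-unitary fusion categories on rules $G+k\abs{G}$ with
  $k$ arbitrarily large.
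\end{cor}

\begin{proof}
  The dimension of $m$ is a root of the irreducible polynomial
  $X^2-n(n+3)X-n$. Conjugate the category by an automorphism of $\C$
  making it the positive root.
\end{proof}

\begin{exmp}
  The first rules are $\Z_{23}+598$, $\Z_{71}+5254$, and
  $\Z_{143}+20878$, with $k=26$, $74$, and $146$.
\end{exmp}

\begin{rem*}
  Write $n+2=u+u^{-1}$ with $u>1$. The Frobenius-Perron dimension of
  the rule is $n(u^3+1)$. For $u$ an odd power of $3$, the second
  factor would be the index of a Borel subgroup in the Ree group
  ${}^2G_2(u)$. We do not prove that the categories can be made unitary.
\end{rem*}

\section{$\W$-algebras}

\begin{conv*}
  Fix $t$ and $n$ as in Theorem~\ref{thm-main}. Let $b>0$ satisfy
  $b^2=(3t+\sqrt{3n})/2$, and let $\kappa=b^{-2}$. Then
  $b^2+3b^{-2}=3t$ and $\kappa<1/2$. Since $3\nmid n$, $\kappa$ is
  irrational.

  Let $\g$ be the Lie algebra $G_2$, with Cartan subalgebra $\h=\h^*$
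  and long roots of norm $2$. Its simple roots are $\alpha_1$ (short)
  and $\alpha_2$ (long). We write $W$ for the Weyl group, $\rho$ for the
  Weyl vector, $Q$ for the root lattice (also the weight lattice),
  $Q_+=\N\alpha_1+\N\alpha_2$, and $P_+$ for the dominant weights. The
  simple module of highest weight $\lambda$ is $E_\lambda$. If $\omega$
  is the highest short root, $E=E_\omega$ has dimension $7$; its weights
  are $0$ and the short roots.

  For a module $M$ over a vertex algebra $U$, $C_jM$ is spanned by the
  $a_{(-j)}x$ with $a$ of positive weight and $x\in M$. We put
  $R_U=U/C_2U$, write $\gr M$ for the associated graded of Li's
  filtration~\cite{Li}, and write $\chi_M$ for the trace of
  $q^{L_0-c/24}$.
\end{conv*}

\begin{defn}
  Define $\phi\colon\h\to\h$ by $\phi\alpha_1=\alpha_2$ and
  $\phi\alpha_2=3\alpha_1$. It is $\sqrt3$ times the reflection
  preserving the dominant chamber. It carries roots to coroots,
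  identifying $\g$ with its Langlands dual $\check\g$. Let $\Lambda$ be
  $Q$ with the form
  \[ \langle\lambda,\mu\rangle
  =(b\lambda-b^{-1}\phi\lambda,\,b\mu-b^{-1}\phi\mu)
  =3t(\lambda,\mu)-2(\lambda,\phi\mu), \]
  and let $G=\Lambda^*/\Lambda$.
\end{defn}

\begin{lem}\label{lem-lattice}\
  \begin{enumerate}[{\normalfont (i)}]
  \item $\Lambda$ is even and positive definite, and $G\cong\Z_n$.
  \item $\langle\rho,\beta\rangle\geq1$ for nonzero $\beta\in Q_+$.
  \item If $w\in W$ and $w\phi\lambda=\phi w\lambda$ for a real
    $\lambda\neq0$, then $w=\pm1$.
  \end{enumerate}
\end{lem}

\begin{proof}
  The Gram matrix of $\alpha_1,\alpha_2$ is
  $\left(\begin{smallmatrix}2t+2&-3t-4\\-3t-4&6t+6\end{smallmatrix}\right)$.
  It has determinant $n$, and coprime entries since $t$ is odd. Also
  $\langle\rho,\alpha_1\rangle=t-2$ and
  $\langle\rho,\alpha_2\rangle=3t-2$. In (iii) the commutator of $w$ and
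  $\phi$ is a rotation fixing $\lambda$, hence trivial. The eigenlines
  of $\phi$ are not mirrors of $W$, so $w=\pm1$.
\end{proof}

\begin{defn}
  Let $\E_\lambda$ be the Weyl module induced from $E_\lambda$ at level
  $\kappa-4$. Let $H$ be principal Drinfeld-Sokolov reduction, the
  cohomology of a complex $\E_\lambda\otimes(\text{ghosts})$. Put
  $\W=H\E_0$. Let $\pi$ be the Heisenberg vertex algebra of $\h$ at
  level $1$, and $S\subset\g$ the Kostant slice.
\end{defn}

\begin{mainthm}[Feigin and Frenkel \cite{FF}, Arakawa \cite{A1,A2},
  Arakawa and Frenkel \cite{AF}]\label{thm-W}\
  \begin{enumerate}[{\normalfont (i)}]
  \item $\gr\W$ is a polynomial ring and $R_\W=\C[S]$. Passing to the
    $C_2$-quotient of the complex induces
    $H\E_\lambda/C_2H\E_\lambda\cong E_\lambda\otimes\C[S]$.
  \item The Miura map embeds $\W$ in $\pi$. The induced map $\h\to S$
    sends $x$ to the element with semisimple part conjugate to $x/b$.
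    The same subalgebra of $\pi$ is the $\W$-algebra of $\check\g$ for
    the parameter $\check\kappa=1/(3\kappa)$.
  \item For $\lambda,\mu\in Q\otimes\mathbb{Q}$, let $F[\lambda,\mu]$ be
    the Fock module of momentum $b(\lambda-\rho)-b^{-1}(\mu-\phi\rho)$,
    and $L[\lambda,\mu]$ the simple $\W$-module with the same highest
    weight. Then $\chi_{F[\lambda,\mu]}=
    q^{\abs{b\lambda-b^{-1}\mu}^2/2}/\eta^2$. The $L[\lambda,\mu]$ are
    self-contragredient, and two are isomorphic iff their labels are
    simultaneously conjugate under $W$.
  \item For $\lambda\in P_+$ and $\mu\in\phi P_+$, the module
    $T_{\lambda,\mu}=L[\lambda+\rho,\mu+\phi\rho]$ is a submodule of
    $F[\lambda+\rho,\mu+\phi\rho]$, with character
    $\sum_w\det(w)\chi_{F[\lambda+\rho,\,w(\mu+\phi\rho)]}$. Moreover
    $T_{\lambda,0}=H\E_\lambda$, and $T_{0,\mu}$ is the reduction of the
    Weyl module of $\check\g$ of highest weight $\mu$.
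  \end{enumerate}
\end{mainthm}

\begin{conv*}
  $F_\nu=F[\nu+\rho,\phi(\nu+\rho)]$ for $\nu\in\Lambda^*$, and
  $T_\lambda=T_{\lambda,\phi\lambda}\subset F_\lambda$ for
  $\lambda\in P_+$. The lowest weight of $F_\nu$ is
  $h_\nu=\frac12\langle\nu,\nu\rangle+\langle\nu,\rho\rangle$.
\end{conv*}

\begin{lem}\label{lem-link} Let $\lambda\in P_+$.
  \begin{enumerate}[{\normalfont (i)}]
  \item The only composition factor of $F_\lambda$ of the form
    $T_{\lambda',\mu'}$ is $T_\lambda$.
  \item For $\nu\in Q$, the multiplicity of $T_\lambda$ in $F_\nu$ is
    $1$ if $\nu+\rho=\pm(\lambda+\rho)$ and $0$ otherwise.
  \item For $0\neq g\in G$, the $\W$-modules $F_\nu$ with $\nu\in g$ are
    simple and pairwise nonisomorphic.
  \end{enumerate}
\end{lem}

\begin{proof}
  A Fock module has the same composition factors as the corresponding
  Verma module, because traces of weight-preserving operators are
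  polynomial in the momentum and the two modules agree generically. By
  \cite{A1} an exact functor takes affine Verma modules to Verma modules
  of $\W$, and their simple quotients to simple quotients or zero. For
  the affine highest weight $\lambda-\kappa\mu-\rho$, the integral real
  roots lie over the roots $\alpha$ with
  \begin{equation}\label{eq-integral}
    (\lambda,\check\alpha)\in\Z,\qquad(\mu,\alpha)\in\Z,
  \end{equation}
  and their reflections send $(\lambda,\mu)$ to
  $(s_\alpha\lambda,\mu)$. By linkage \cite{KK}, every composition
  factor of $F[\lambda,\mu]$ is therefore some $L[w\lambda,\mu]$, with
  $w$ a product of such reflections. This gives (i).

  For (ii), put $\lambda'=\lambda+\rho$ and $\nu'=\nu+\rho$. If
  $T_\lambda$ occurs, then $\nu'=w\lambda'$ and
  $\phi\nu'=w'\phi\lambda'$ for some $w,w'$. Comparing lowest weights
  gives $(w\lambda',w'\phi\lambda')\geq(\lambda',\phi\lambda')$. Since
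  $\lambda'$ and $\phi\lambda'$ are strictly dominant, $w=w'$. So
  $w=\pm1$ by Lemma~\ref{lem-lattice}(iii), and then the highest weights
  agree.

  For (iii), the coroots $\check\alpha$ and $\phi\alpha$ have different
  lengths, so they span a sublattice of index $1$ or $2$ in the coroot
  lattice. Thus \eqref{eq-integral} for $(\nu',\phi\nu')$ would give
  $2g=0$. By Lemma~\ref{lem-lattice}(iii), so would an isomorphism
  between two of the $F_\nu$. But $n$ is odd.
\end{proof}

\begin{defn}
  Let $p$ be a character of $R_U$. For a $U$-module $M$, let $\Phi_pM$
  be its quotient by all $a_{(-j)}x-\delta_{j,1}p(a)x$ with $j\geq1$.
  \emph{Generators} of $M$ are homogeneous vectors forming a basis
  modulo $C_1M$; their number is $r(M)$.

  Let $f$ be a functional on $\Phi_pN$. Apply a composite of
  intertwining operators with values in $N$ to vectors $x^i\in M_i$
  placed at points $z_i$, and then apply $f$. The result is a
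  \emph{correlation function} $f(x^1,\dots,x^l)$. We write $\Gamma$ for
  the vector of its values on generators.
\end{defn}

\begin{lem}\label{lem-ward}
  Let $U=\W$ and let the $M_i$ be $C_1$-cofinite. Then
  $f(x^1,\dots,x^l)$ is a combination of the entries of $\Gamma$ whose
  coefficients are polynomials in the $(z_i-z_j)^{-1}$. Moreover
  \begin{equation}\label{eq-ode}
    \partial_{z_i}\Gamma=(D_i+B_i)\Gamma,
  \end{equation}
  where the entries of $B_i$ are such polynomials without constant term,
  and $D_i$ is a constant matrix acting on the $i$th index. These
  matrices depend only on $p$ and the $M_i$. If the generators give a
  basis of $\Phi_pM_i$, then $D_i$ is the matrix of $L_{-1}$ on it.
\end{lem}

\begin{proof}
  By the Jacobi identity,
  \begin{multline}\label{eq-ward}
    f(\dots,a_{(-j)}x^i,\dots)=\delta_{j,1}p(a)f(x^1,\dots,x^l)\\
    -\sum_{i'\neq i}\sum_{s\geq0}\binom{-j}{s}(z_{i'}-z_i)^{-j-s}
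    f(\dots,a_{(s)}x^{i'},\dots).
  \end{multline}
  If $a$ has positive weight, each term on the right has smaller total
  weight. Induct, and apply the result to $L_{-1}x^i$.
\end{proof}

\begin{lem}\label{lem-rank}
  For a $\W$-module $N$ put $\rk N=\limsup_{q\to1^-}\chi_N/\chi_\W$.
  \begin{enumerate}[{\normalfont (i)}]
  \item $\rk T_{\lambda,\phi\mu}=\dim E_\lambda\dim E_\mu$, and the
    upper limit is a limit.
  \item A surjection $M\to N$ with $r(M)\leq\rk N$ and $r(M)$ finite is
    bijective.
  \end{enumerate}
\end{lem}

\begin{proof}
  Part (i) follows from Theorem~\ref{thm-W}(iv) as in Weyl's dimension
  formula. For (ii), $\gr M$ is a quotient of a free $\gr\W$-module $P$
  of rank $r(M)$ \cite{Li}. If $P\to\gr N$ had a nonzero kernel, the
  kernel would contain a free graded submodule of rank $1$, since
  $\gr\W$ is a domain. Then $\rk N\leq r(M)-1$.
\end{proof}

An intertwining operator $\Y$ of Weyl modules, tensored with the vertex
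operator of the ghosts, commutes with the differential. So it induces an
intertwining operator $H\Y$. Every $\xi\in\g$ is a character of
$R_{\E_0}$, with $\Phi_\xi\E_\lambda=E_\lambda$, and $L_{-1}$ acts there
as $\xi/\kappa$ by the Sugawara formula. For $\xi\in S$,
Theorem~\ref{thm-W}(i) identifies this space with
$\Phi_\xi T_{\lambda,0}$.

\begin{lem}\label{lem-reduce}
  Let $\Y\colon\E_\lambda\times\E_\mu\to\E_\nu$ be an intertwining
  operator, $\xi\in S$, and $f\in E_\nu^*$. The series $f(\Y(v,z)v')$
  with $v\in E_\lambda$, $v'\in E_\mu$ have the same span over $\C(z)$
  as the series $f(H\Y(x,z)x')$. In particular $H\Y\neq0$ if $\Y\neq0$.
\end{lem}

\begin{proof}
  Extend $\xi$ by zero on the ghosts, and represent $x,x'$ by cocycles
  with images $\bar x\in E_\lambda$, $\bar x'\in E_\mu$. Apply
  \eqref{eq-ward} in the complex, graded so that currents have weight
  $1$ and ghosts $1/2$. This writes $f(H\Y(x,z)x')$ as the value of
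  $v\otimes v'\mapsto f(\Y(v,z)v')$ on an element of
  $\bar x\otimes\bar x'+z^{-1}(E_\lambda\otimes E_\mu)[z^{-1}]$. When
  $\bar x$ and $\bar x'$ run over bases, these elements form a basis
  over $\C(z)$.
\end{proof}

\begin{mainthm}[Huang \cite{H2}; Kazhdan and Lusztig \cite{KL}, Zhang
  \cite{Z}]\label{thm-tensor}
  The $C_1$-cofinite grading-restricted generalized modules over a
  vertex operator algebra form a vertex tensor category, and so a
  braided tensor category with product $\boxtimes$. The finite sums of
  the $\E_\lambda$ form such a category $KL_\kappa$, braided equivalent
  to the finite-dimensional weight modules of $U_v(\g)$ with
  $v=e^{\pi i/(3\kappa)}$.
\end{mainthm}

\begin{prop}\label{prop-tensor}
  The sums of the $T_{\lambda,\mu}$ form a tensor subcategory, braided
  equivalent to the Deligne product of $KL_\kappa$ and
  $KL_{\check\kappa}$, with
  $T_{\lambda,\mu}\cong T_{\lambda,0}\boxtimes T_{0,\mu}$.
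\end{prop}

\begin{rem*}
  For simply laced Lie algebras, $H$ is shown to be a braided tensor
  functor in \cite{CDN}, by a coset construction not available for
  $G_2$.
\end{rem*}

\begin{proof}
  First, $r(M\boxtimes N)\leq r(M)r(N)$, an inequality due to
  Nahm~\cite{Na}. Indeed a functional on $M\boxtimes N$ killing $C_1$ is
  determined by its vector $\Gamma$, which solves the fixed system
  \eqref{eq-ode}.

  Reducing the universal intertwining operator gives a natural map
  \[ H\E_\lambda\boxtimes H\E_\mu\to H(\E_\lambda\boxtimes\E_\mu). \]
  The associativity, braiding and unit constraints are characterized by
  identities between matrix coefficients of products and iterates of
  intertwining operators. Those of the reduced operators are computed on
  cocycles, where only finitely many $\h$-weights occur in each
  coefficient. So these maps respect the constraints. They are
  surjective by Lemma~\ref{lem-reduce}, the target being semisimple, and
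  hence bijective by Lemma~\ref{lem-rank}. Thus $H$ is a braided tensor
  functor, and likewise for $\check\g$. In particular $T_{\lambda,0}$ is
  rigid and self-dual.

  Let $P=T_{\lambda,0}\boxtimes T_{0,\mu}$. The Heisenberg intertwining
  operator maps $P$ onto a submodule of a Fock module containing
  $T_{\lambda,\mu}$. By Lemma~\ref{lem-rank} this map is injective.
  Rigidity and the symmetry of intertwining operators now give
  \[ 0\neq\Hom(T_{\lambda,\mu},P)
  \cong\Hom(T_{\lambda,0}\boxtimes T_{\lambda,\mu},T_{0,\mu})
  \cong\Hom(P,T_{\lambda,\mu}). \]
  So $P\cong T_{\lambda,\mu}$, again by Lemma~\ref{lem-rank}. The double
  braiding on $P$ is $e^{-2\pi i(\lambda,\mu)}=1$. Hence the two
  functors combine to a braided tensor functor on the Deligne product.
  It takes distinct simple objects to distinct simple objects.
\end{proof}

\section{Ree algebras}

Since $1/(3\kappa)+1/(3\check\kappa)=t$, the quantum parameters of
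$KL_\kappa$ and $KL_{\check\kappa}$ are $v$ and $-v^{-1}$. They are
transcendental, and Kuperberg's presentation~\cite{Ku} of the braided
category of $U_v(\g)$-modules involves only $v^2$. So
$KL_{\check\kappa}$ is $KL_\kappa$ with the reversed braiding.

\begin{defn}
  The \emph{Ree algebra} is
  \[ A=\bigoplus_{\lambda\in P_+}T_\lambda, \]
  the image under Proposition~\ref{prop-tensor} of the canonical
  commutative algebra attached to this braid-reversing
  equivalence~\cite{CKM2}.
\end{defn}

The weights $h_\lambda$ are integers, tend to infinity, and exceed $1$
for $\lambda\neq0$. By \cite{HKL,CMY}, $A$ is a vertex operator algebra
extending $\W$. The component $T_\lambda\boxtimes T_\mu\to T_\nu$ of its
product is nonzero iff $E_\nu\subset E_\lambda\otimes E_\mu$. So $A$ is
simple. It has a one-dimensional space of weight $0$ and nothing of
weight $1$, so it is self-contragredient.

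\begin{lem}\label{lem-char}
  Let $\Lambda_s$ be the hexagonal lattice of minimal norm $2s$, and
  write $\Theta$ for theta series. Then
  \[ \eta^2\chi_A=\frac12\Theta_\Lambda
  -\frac16\sum_{s=t-1}^{t+1}\Theta_{\Lambda_s},\qquad
  \eta(\tau)^2\chi_A(-1/\tau)=\frac{\Theta_{\Lambda^*}}{2\sqrt n}
  -\sum_{s=t-1}^{t+1}\frac{\Theta_{\Lambda_s^*}}{6\sqrt3\,s}. \]
\end{lem}

\begin{proof}
  By Theorem~\ref{thm-W}, $\eta^2\chi_A$ is the sum of
  $\sum_w\det(w)q^{\abs{b\lambda-b^{-1}w\phi\lambda}^2/2}$ over strictly
  dominant $\lambda$. This expression is $W$-invariant in $\lambda$ and
  vanishes on the walls, so we may sum over $Q$ and divide by $12$. For
  $\det w=1$ the six maps $w\phi$ are $W$-conjugate to $\phi$, and each
  gives $\Theta_\Lambda$. For $\det w=-1$ they are $\sqrt3$ times the
  rotations by odd multiples of $30^\circ$. These give the forms
  $3s\abs{\lambda}^2$ with $s=t-1,t,t+1$, twice each. The second formula
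  is Poisson summation, as $\det\Lambda_s=3s^2$.
\end{proof}

\begin{mainthm}\label{thm-C2}
  $A$ is $C_2$-cofinite.
\end{mainthm}

\begin{defn}
  Let $V=\bigoplus_{\nu\in Q}F_\nu$ be the lattice vertex algebra of
  $\Lambda$, with weights given by the conformal vector of
  $\W\subset\pi=F_0$. Its simple modules are
  $V_g=\bigoplus_{\nu\in g}F_\nu$ for $g\in G$. Let
  $A^\circ=\bigoplus_{\lambda\in P_+}T_\lambda\subset V$.
\end{defn}

\begin{lem}\label{lem-degenerate}
  $A^\circ$ is a subalgebra of $V$. After rescaling the $T_\lambda$, its
  product is the top component
  $T_\lambda\boxtimes T_\mu\to T_{\lambda+\mu}$ of the product of $A$.
\end{lem}

\begin{proof}
  By Proposition~\ref{prop-tensor} and Lemma~\ref{lem-link}(i), the
  product of $T_\lambda$ and $T_\mu$ in $V$ spans $T_{\lambda+\mu}$.
  Since $\Hom(T_\lambda\boxtimes T_\mu,T_{\lambda+\mu})$ is a line, the
  two products differ by a function $P_+\times P_+\to\C^\times$. Both
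  are vertex algebra products, so the function is a symmetric
  $2$-cocycle. It is a coboundary because $P_+\cong\N^2$.
\end{proof}

\begin{mainthm}\label{thm-embed}
  There is a weight-preserving embedding of vertex algebras
  $\iota\colon A\to V$ such that
  $\iota(a)\in a+\bigoplus_{0\neq\beta\in Q_+}F_{\lambda-\beta}$ for
  $a\in T_\lambda$.
\end{mainthm}

\section{Proof of Theorem~\ref{thm-C2}}

We show that $R_A$ is finite over $R_\W$ and supported at one point. For
the second claim we estimate the growth of a two-point function in two
ways.

\begin{lem}\label{lem-finite}
  $R_A$ is a finitely generated $R_\W$-module.
\end{lem}

\begin{proof}
  Let $f\neq0$ be a homogeneous functional of weight $h$ on $A$, killing
  $C_2A$ and all $a_{(-1)}A$ with $a\in\W$ of positive weight. By
  Nakayama's lemma it is enough to bound $h$. Choose $\lambda$ with
  $f(T_\lambda)\neq0$ and write it as a sum
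  $\lambda_1+\dots+\lambda_l$ of fundamental weights. The vectors
  $x^1_{(j_1)}\cdots x^l_{(j_l)}1$ with $x^i\in T_{\lambda_i}$ span a
  $\W$-module containing $T_\lambda$. So $f$ is nonzero on one of them,
  and by Lemma~\ref{lem-ward} we may take the $x^i$ to be generators.
  Such a vector lies in the term of Li's filtration of index
  $-\sum(j_i+1)$, hence in $C_2A$ if that index is positive. So $h$ is
  at most the total weight of the $x^i$, giving
  $h_\lambda\leq h\leq Cl$ for a constant $C$. Since $h_\lambda$ grows
  quadratically in $l$, both $l$ and $h$ are bounded.
\end{proof}

\begin{defn}
  Let $\Omega$ be the Casimir tensor on $E\otimes E$. Its eigenvalues
  are rational, and it acts by $-4$ on a nonzero invariant tensor $K_0$.
  Define homogeneous polynomial maps $K_N\colon\g\to E\otimes E$ by
  \begin{equation}\label{eq-rec}
    \Bigl(N-\frac{\Omega+4}{\kappa}\Bigr)K_N(y)=(y\otimes1)K_{N-1}(y).
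  \end{equation}
  Their sum $K$ is entire and equivariant. For $y\in\h$, let
  $\type(y)=\limsup(N!\abs{K_N(y)})^{1/N}$ be the exponential type of
  $z\mapsto K(zy)$.
\end{defn}

The \emph{rate} of a function along a ray is the upper limit of its
logarithm of norm divided by $\abs z$. For an entire function of
exponential type, the rate depends continuously on the ray, and its
maximum is the type.

\begin{lem}\label{lem-lower}
  Let $0\neq y\in\h$, and let $\nu$ range over the weights of $E$.
  \begin{enumerate}[{\normalfont (i)}]
  \item $\type(y)$ is at least the smallest nonzero $\abs{(\nu,y)}$.
  \item If $y$ is regular, $\type(y)\geq\max\abs{(\nu,y)}$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Put $D=y\otimes1$. All $K_N=K_N(y)$ have weight $0$. Suppose $N$ is
  least with $DK_N=0$. Then $N\geq1$ and $K_N\neq0$. Projecting
  \eqref{eq-rec} to $\ker D$ shows that $\kappa N-4$ is an eigenvalue of
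  the Casimir tensor of the centralizer of $y$. Those eigenvalues are
  rational, a contradiction. Let $a$ be the smallest nonzero
  $\abs{(\nu,y)}$, and use a norm making the weight spaces orthogonal.
  Then \eqref{eq-rec} gives $N\abs{DK_N}\geq(a-O(1/N))\abs{DK_{N-1}}$,
  proving (i).

  Let $\mathcal U\subset\h$ be the convex open set where
  $\re(\omega-\nu,y)>0$ for all weights $\nu\neq\omega$. On the zero
  weight space, $K(zy)$ solves the linear equation with matrix
  $D+(\Omega+4)/(\kappa z)$. For $y\in\mathcal U$ the eigenvalue
  $(\omega,y)$ of $D$ is simple there and has strictly largest real
  part. By the standard asymptotics of such equations,
  \[ c(y)=\lim_{z\to+\infty}z^{-10/(3\kappa)}e^{-z(\omega,y)}K(zy) \]
  exists locally uniformly on $\mathcal U$, and lies on the line where
  the two factors have weights $\omega$ and $-\omega$. The rate of
  $K(zy)$ on $z>0$ equals $\re(\omega,y)$ if $c(y)\neq0$, and is smaller
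  otherwise.

  On regular $y\in\h$ the function $K$ satisfies the dynamical equations
  \begin{equation}\label{eq-dyn}
    \partial_xK=\Bigl(x\otimes1+\frac1\kappa\sum_{\alpha>0}
    \frac{(\alpha,x)}{(\alpha,y)}\,e_{-\alpha}e_\alpha\Bigr)K
    \qquad(x\in\h),
  \end{equation}
  where $e_{\pm\alpha}$ are dual root vectors acting diagonally. Indeed,
  these operators commute with the Knizhnik-Zamolodchikov operator
  \cite{FMTV}. So the difference of the two sides is another solution of
  the recursion \eqref{eq-rec}. Its initial term vanishes because $K_0$
  is invariant, and so it is zero. Take the $(\omega,-\omega)$ component
  of \eqref{eq-dyn} at $zy$ and pass to the limit. This gives
  $dc=c\sum_\alpha k_\alpha\,d\log(\alpha,y)$ with constants $k_\alpha$.
  The regular points of $\mathcal U$ form a connected set, so $c$
  vanishes at none of them or vanishes identically.

  Suppose $c\equiv0$. Choose $y$ whose nonzero eigenvalues on $E$ are
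  the sixth roots of unity. All but six of the rays $e^{i\theta}y$ lie
  in $W\mathcal U$, so $K$ has rate less than $1$ on them. On the other
  six its rate is at most $\sqrt3/2$. Thus $\type(y)<1$, contradicting
  (i). Finally, for regular $y$ the numbers $(\nu,y)$ are distinct.
  After applying $W$ and multiplying by a phase, $y\in\mathcal U$ and
  $(\omega,y)=\max\abs{(\nu,y)}$. This proves (ii).
\end{proof}

\begin{lem}\label{lem-halfplane}
  Let $D$ be a square matrix, with spectral projector $\Pi$ for the
  eigenvalue $0$. Let $\mathbb H\ni0$ be a closed half-plane bounded by
  a line through $0$, on which $e^{\alpha z}$ is unbounded for every
  nonzero eigenvalue $\alpha$. If $\Gamma$ is bounded and holomorphic on
  $\mathbb H$ and $\abs{\Gamma'-D\Gamma}\leq\epsilon\abs\Gamma$ with
  $\epsilon$ small, then
  $\abs{\Gamma(0)-\Pi\Gamma(0)}=O(\epsilon)\abs{\Gamma(0)}$. The
  constants depend only on $D$ and $\mathbb H$.
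\end{lem}

\begin{proof}
  Choose $\delta>0$ and unit vectors $u_\alpha\in\mathbb H$ with
  $\re(\alpha u_\alpha)>2\delta$. Put $R=\Gamma'-D\Gamma$ and
  $M=\sup e^{-\delta\abs z}\abs{\Gamma(z)}$. Subscripts denote spectral
  components. Since $\Gamma$ is bounded,
  \begin{align*}
    \Gamma_\alpha(z)&=-\int_0^\infty e^{-su_\alpha D}
    R_\alpha(z+su_\alpha)\,u_\alpha\,ds\qquad(\alpha\neq0),\\
    \Gamma_0(z)&=e^{zD}\Gamma_0(0)+\int_0^ze^{(z-s)D}R_0(s)\,ds.
  \end{align*}
  Both integrals are $O(\epsilon Me^{\delta\abs z})$. Hence
  $M=O(\abs{\Gamma(0)}+\epsilon M)$, so $M=O(\abs{\Gamma(0)})$. Now put
  $z=0$ in the first formula.
\end{proof}

Let $f$ be a character of $R_A$. It restricts to a point $\xi\in S$. Let
$y\in\h$ be conjugate to the semisimple part of $\xi/\kappa$. Put
$X=T_{\omega,0}$ and $\check X=T_{0,\phi\omega}$. The eigenvalues of
$L_{-1}$ on $\Phi_\xi X$ are the $(\nu,y)$, with $\nu$ a weight of $E$.
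By Theorem~\ref{thm-W}(ii), those on $\Phi_\xi\check X$ are the
$\kappa(\phi\nu,y)$. Let $\Sigma$ be the intersection of these two
sets, and $\abs\Sigma$ the largest modulus of its elements.

\begin{lem}\label{lem-upper}
  $\type(y)\leq\abs\Sigma$.
\end{lem}

\begin{proof}
  Let $\Y\colon X\times\check X\to T_\omega$ be the universal
  intertwining operator. Consider the correlation function which at
  $z_2=0$ and $\abs{z_3}>\abs{z_1}$ is
  \begin{equation}\label{eq-three}
    f\bigl(Y_A(a,z_3)\Y(x,z_1)\check x\bigr),\qquad
    x\in X,\ \check x\in\check X,\ a\in T_\omega.
  \end{equation}
  Let $\Gamma_N$ be the part of its vector $\Gamma$ coming from the
  weight $N$ component of $f$. By Theorem~\ref{thm-tensor}, $\Gamma_N$
  is a multivalued holomorphic function of distinct $z_1,z_2,z_3$, with
  homogeneous entries. Euler's identity and \eqref{eq-ode} express
  $N\Gamma_N$ through $\Gamma_N,\dots,\Gamma_{N-j}$, where $j$ and the
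  coefficients do not depend on $N$. So $\sum\Gamma_N$ converges locally
  uniformly.

  Since $f$ kills $C_2A$, $\Gamma$ is translation invariant and
  \eqref{eq-three} has no positive powers of $z_3$. Fix $z_2=0$ and
  $z_1>0$. Each $\Gamma_N$ is then holomorphic in $z_3$ on the Riemann
  sphere minus $[0,z_1]$. By the maximum principle, so is $\Gamma$.

  Let $C$ be large and $z_1\geq C$. Take a half-plane of $z_3$ whose
  boundary passes through $-C$ and whose inner normal is generic and
  close to $-1$. On it $\Gamma$ is bounded and the $B_i$ are $O(1/C)$.
  By Lemma~\ref{lem-halfplane}, $\Gamma(z_1,0,-C)$ lies in the
  generalized kernel of $D_3$ up to a relative error $O(1/C)$. By
  translation invariance the same holds for $D_1+D_2+D_3$. The $D_i$
  commute, and on the intersection of these two generalized kernels the
  eigenvalues of $D_1$ lie in $\Sigma$. Let $\Pi$ be the spectral
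  projector of $D_1$ for $\Sigma$. At $z_3=-C$ we obtain
  \[ \abs\Gamma\leq2\abs{\Pi\Gamma},\qquad
  \partial_{z_1}\Pi\Gamma=D_1\Pi\Gamma+O(1/C)\abs{\Pi\Gamma}. \]
  Given $\delta>0$, we can thus choose $C$ so that $\Gamma(z_1,0,-C)$
  has rate at most $\abs\Sigma+\delta$ as $z_1\to+\infty$.

  For $\abs{z_3}<z_1$ the continuation of \eqref{eq-three} has the form
  $f(\Y_1(x,z_1)\Y_2(a,z_3)\check x)$, where $\Y_2$ is the universal
  intertwining operator into $T_\omega\boxtimes\check X$. The exponents
  of $z_3$ lie in finitely many cosets of $\Z$. So each coefficient is
  recovered by Cauchy's formula from finitely many turns around
  $\abs{z_3}=C$. Along these turns the coefficients of \eqref{eq-ode}
  are bounded, uniformly in $z_1\geq2C$. By Lemma~\ref{lem-ward},
  $f(\Y_1(x,z)x')$ therefore has rate at most $\abs\Sigma$ on $z>0$, for
  all $x\in X$ and $x'\in T_\omega\boxtimes\check X$.

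  Take $x'$ in the summand $X$ of $T_\omega\boxtimes\check X$. There
  $\Y_1$ has values in $\W$, the only constituent common to
  $X\boxtimes X$ and $A$. It is nonzero, because the product
  $T_\omega\boxtimes T_\omega\to\W$ is nonzero and no other summand
  pairs with $X$ into $\W$. So it is the reduction of a nonzero
  intertwining operator $\E_\omega\times\E_\omega\to\E_0$. By
  \eqref{eq-ward} the two-point function of the latter solves the
  Knizhnik-Zamolodchikov equation, and so is a multiple of
  $z^{-4/\kappa}K(-z\xi/\kappa)$ under $E^*\cong E$. By
  Lemma~\ref{lem-reduce} it has rate at most $\abs\Sigma$.

  Since $-1\in W$, we may conjugate $-\xi/\kappa$ to $y+e$ with $e$
  nilpotent and $[y,e]=0$. Choose a cocharacter $\gamma$ fixing $y$ with
  $\gamma(s)e=s^2e$. Then $K(zy+s^2ze)=\gamma(s)K(zy+ze)$, so $K(zy)$ is
  the $\gamma$-invariant component of $K(zy+ze)$. Thus $K(zy)$ has rate
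  at most $\abs\Sigma$ on $z>0$. Replacing $f$ by
  $f\circ e^{i\theta L_0}$ multiplies $y$ by $e^{i\theta}$, which gives
  the same bound on every ray.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-C2}]
  Suppose $y\neq0$. If $y$ is not regular, it is a multiple of a
  rational vector. Then $\Sigma=\{0\}$ since $\kappa$ is irrational, and
  Lemma~\ref{lem-upper} contradicts Lemma~\ref{lem-lower}(i). If $y$ is
  regular, write each long root $\phi\nu$ as a sum of two short roots to
  get
  \[ \abs\Sigma\leq2\kappa\max\abs{(\nu,y)}<\max\abs{(\nu,y)}. \]
  Now Lemma~\ref{lem-upper} contradicts Lemma~\ref{lem-lower}(ii). So
  every character of $R_A$ lies over the nilpotent point of $S$. By
  Lemma~\ref{lem-finite}, $R_A$ is finite-dimensional.
\end{proof}

\section{Proof of Theorem~\ref{thm-embed}}

We deform the inclusion $A^\circ\subset V$ order by order. The next
lemma removes the obstructions. \emph{Graded} means graded by $Q$ and by
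weight.

\begin{lem}\label{lem-split}
  Let $0\neq\beta\in Q_+$. Let $0\to V\to B\to A^\circ\to0$ be an
  extension of graded vertex algebras by an ideal of square zero, which
  is $V$ as an $A^\circ$-module, with $F_{\lambda-\beta}$ in degree
  $\lambda$. Then there is a graded splitting $A^\circ\to B$.
\end{lem}

\begin{proof}
  Let $\bigoplus\bar F_\lambda$ be the lattice vertex algebra of
  $\Lambda$ with the negative of its form. For a graded vertex algebra
  $B$ put $B^\sharp=\bigoplus B_\lambda\otimes\bar F_\lambda$. The
  kernel of $B^\sharp\to A^{\circ\sharp}$ is
  $M=\bigoplus F_{\lambda-\beta}\otimes\bar F_\lambda$. The vector
  $\gamma=e^\rho\otimes\bar e^\rho\in A^{\circ\sharp}$ is the
  exponential of an isotropic lattice vector $c$, so all factors commute
  in
  \[ Y(\gamma,z)=e^cz^{c_{(0)}}
  \exp\Bigl(\sum_{j>0}c_{(-j)}\frac{z^j}{j}\Bigr)
  \exp\Bigl(-\sum_{j>0}c_{(j)}\frac{z^{-j}}{j}\Bigr). \]
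  Any vector is killed by all long enough products of $c_{(j)}$ with
  $j>0$. On $A^{\circ\sharp}$ we have $c_{(0)}=0$, so any vector there
  is killed by all long enough products of $\gamma_{(j)}$ with
  $j\geq0$. On $M$ we have $c_{(0)}=-N$, where
  $N=\langle\rho,\beta\rangle\geq1$. So $\gamma_{(N-1)}$ acts on $M$ as
  $e^c$ times a locally unipotent operator, and is invertible.

  \emph{Step 1.} Consider the cohomology of the abelian Lie conformal
  algebra $\C[\partial]\gamma$ with coefficients in $M$ \cite{BKV}. The
  basic complex consists of the skew-symmetric elements of
  $M[\zeta_1,\dots,\zeta_i]$, with the Koszul differential of the
  commuting operators $\gamma_{(j)}$, $j\geq0$. Applying
  $\partial_{\zeta_1}^{N-1}$ at $\zeta_1=0$ is a null-homotopy of
  $\gamma_{(N-1)}$, so this complex is acyclic. The reduced complex is
  the cokernel of the injective chain map $\partial+\sum\zeta_j$, so it
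  is acyclic too. In degree $0$ this says
  \begin{equation}\label{eq-H0}
    u\in M,\quad u_{(0)}\gamma=0\quad\Longrightarrow\quad u\in\partial M.
  \end{equation}
  In degree $2$ it says that abelian extensions split. Thus $\gamma$ has
  a lift $\tilde\gamma\in B^\sharp$, which we may take homogeneous, all
  of whose modes commute.

  \emph{Step 2.} Let $B'\subset B^\sharp$ consist of the vectors killed
  by all long enough products of $\tilde\gamma_{(j)}$ with $j\geq0$. By
  the commutator formula it is a graded subalgebra, and $B'\cap M=0$.
  Suppose $a\in A^{\circ\sharp}$ is killed by all products of length
  $l$. Since $\tilde\gamma_{(N-1)}$ is invertible on $M$, some lift
  $\tilde a$ is killed by $\tilde\gamma_{(N-1)}^l$. A product of length
  $l$ sends $\tilde a$ to a vector of $M$ killed by
  $\tilde\gamma_{(N-1)}^l$, that is, to zero. So $B'$ maps
  isomorphically onto $A^{\circ\sharp}$, and we get a graded splitting
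  $\sigma\colon A^{\circ\sharp}\to B^\sharp$.

  \emph{Step 3.} Let $J_1,J_2$ be orthonormal generators of the
  Heisenberg algebra $\bar F_0$, and write $\sigma J_i=J_i+u_i$. As
  $\sigma$ is graded, $u_{i(0)}\gamma=0$. By \eqref{eq-H0},
  $u_i=\partial v_i$ with $v_i\in F_{-\beta}\otimes\bar F_0$. Regard
  this space as differential polynomials in the $J_i$ with coefficients
  in $F_{-\beta}$, and put
  $P_{ij}(\zeta)=\sum_s\zeta^s\,\partial v_j/\partial J_i^{(s)}$. The
  $\sigma J_i$ have the same brackets as the $J_i$, which means
  \[ \zeta(\zeta+\partial)
  \bigl(P_{ij}(\zeta)-P_{ji}(-\zeta-\partial)\bigr)=0. \]
  So the $v_i$ satisfy the Helmholtz condition, and are the variational
  derivatives $\delta v/\delta J_i$ of
  $v=\sum_{j,s}J_jv_j^{[s]}/(s+1)$. Here $v_j^{[s]}$ is the part of
  degree $s$ in the $J$ variables. Then
  $v_{(0)}J_i=\partial(\delta v/\delta J_i)=u_i$. After composing with
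  the graded automorphism $1-v_{(0)}$, we may assume that $\sigma$ fixes
  $\bar F_0$. It then commutes with the Heisenberg action, so
  $\sigma=\sigma'\otimes1$ for a graded linear section
  $\sigma'\colon A^\circ\to B$. Comparing the coefficients of
  $\bar e^{\lambda+\mu}$ in products of $a\otimes\bar e^\lambda$ and
  $a'\otimes\bar e^\mu$ shows that $\sigma'$ is a homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-embed}]
  Let $\C[Q_+]$ have basis $u^\beta$, of degree $\beta$ and weight $0$,
  and let $\mathfrak m$ be spanned by the $u^\beta$ with $\beta\neq0$.
  Let $\tilde A$ be the Rees algebra $A\otimes\C[Q_+]$, in which the
  component $T_\lambda\boxtimes T_\mu\to T_\nu$ of the product is
  multiplied by $u^{\lambda+\mu-\nu}$. By Lemma~\ref{lem-degenerate},
  $\tilde A/\mathfrak m\tilde A=A^\circ$.

  Let $I'\subset I\subset\mathfrak m$ be monomial ideals with
  $I/I'=\C u^\beta$. Suppose we have a graded $\C[Q_+]$-linear
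  homomorphism $\tilde A\to V\otimes\C[Q_+]/I$ which reduces to
  $A^\circ\subset V$. Its fiber product $P$ with $V\otimes\C[Q_+]/I'$ is
  an extension of $\tilde A$ by $u^\beta V$. Since $\tilde A$ is free
  over $\C[Q_+]$, the quotient $B=P/\mathfrak mP$ is an extension as in
  Lemma~\ref{lem-split}, and $P=\tilde A\times_{A^\circ}B$. A splitting
  of $B$ therefore lifts our homomorphism to $V\otimes\C[Q_+]/I'$.

  In the limit we get a graded homomorphism from $\tilde A$ to formal
  series in the $u^\beta$ with coefficients in $V$. The weight spaces of
  $V$ are finite-dimensional, so each series is finite. Put every
  $u^\beta=1$. The resulting map is injective because $A$ is simple.
\end{proof}

\section{Proof of Theorem~\ref{thm-main}}

\begin{conv*}
  $A$ and its subalgebra $\W$ act on each $V_g$ through $\iota$. Order
  $Q$ totally, compatibly with addition and with $Q_+$ positive. This
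  filters $V_g$ by $\W$-submodules with factors $F_\nu$. \emph{Large}
  $\lambda$ means all $\lambda\in P_+$ in some translate of $P_+$.
\end{conv*}

\begin{lem}\label{lem-sub}
  A nonzero $Q$-graded $A^\circ$-submodule of $V$ contains $T_\lambda$
  for large $\lambda$. A nonzero $A$-submodule of $V$ has $T_\lambda$ as
  a $\W$-composition factor for large $\lambda$.
\end{lem}

\begin{proof}
  Let $0\neq x\in F_\nu$ and let $\lambda$ be a fundamental weight. The
  lowest coefficient of $Y(e^\lambda,z)x$ has smaller Heisenberg level
  than $x$, unless $\lambda_{(j)}x=0$ for all $j>0$. The fundamental
  weights span $\h$, so by iterating we reach some $e^{\nu'}$. From it
  we reach every $e^\lambda$ with $\lambda\in\nu'+P_+$. For the second
  claim, apply the first to the span of the leading terms.
\end{proof}

\begin{lem}\label{lem-conformal}
  The conformal vector of $A$ is a conformal vector of $V$, and gives
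  the same $L_{-1}$ and $L_0$ on each $V_g$ as the original one. For
  this conformal vector, $V$ is self-contragredient.
\end{lem}

\begin{proof}
  On $V$ the difference of the two operators $L_{-1}$, or of the two
  $L_0$, commutes with $A$ and strictly lowers the filtration. If it is
  nonzero, its leading part is a nonzero $A^\circ$-endomorphism of some
  degree $-\beta\neq0$. By Lemma~\ref{lem-sub}, $T_\lambda$ is then a
  composition factor of $F_{\lambda+\beta}$ for large $\lambda$,
  contradicting Lemma~\ref{lem-link}(ii). On $V_g$ the differences now
  commute with $V$ and lower the filtration, so they vanish by Schur's
  lemma. The contragredient of $V$ is some $V_g$, and only $V$ has
  vectors of the minimal weight $h_{-\rho}$.
\end{proof}

\begin{lem}\label{lem-end}
  $\End_A(V_g)=\C$ for $g\neq0$, and $\dim\End_A(V)\leq2$.
\end{lem}

\begin{proof}
  Let $g\neq0$. By Lemma~\ref{lem-link}(iii), $V_g$ is multiplicity-free
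  over $\W$. So an endomorphism preserves the filtration and is
  determined by the scalars $c_\nu$ by which it acts on the $F_\nu$.
  Commuting with $\iota(e^\lambda)$ forces $c_{\nu+\lambda}=c_\nu$ for
  $\lambda\in P_+$. Hence all the $c_\nu$ agree.

  By Theorem~\ref{thm-C2}, $V$ has finite length over $A$. We have
  $\Hom_A(A,V)=\ker L_{-1}=\C$. Dualizing $\iota$ gives a surjection
  $\varepsilon\colon V\to A$. By Lemma~\ref{lem-link}(ii), each
  $T_\lambda$ occurs twice in $V$, while it occurs once in $A$.

  Suppose $\varepsilon\iota=0$. Then $A$ occurs twice in $V$, and no
  other composition factor involves any $T_\lambda$. By
  Lemma~\ref{lem-sub} the socle of $V$ is $A$. So $\dim\End_A(V)$ is at
  most the multiplicity of $A$, which is $2$.

  Otherwise $V=A\oplus\St$, where $\St$ is self-contragredient and
  involves each $T_\lambda$ once. By Lemma~\ref{lem-sub} its socle is
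  simple and involves $T_\lambda$ for large $\lambda$. Dually, so does
  its top. Hence $\St$ is simple, and $\St\not\cong A$ because
  $\Hom_A(A,V)=\C$.
\end{proof}

\begin{mainthm}[McRae \cite{Mc}]\label{thm-McRae}
  The grading-restricted generalized modules over a simple, $\N$-graded,
  self-contragredient, $C_2$-cofinite vertex operator algebra form a
  modular tensor category, possibly not semisimple.
\end{mainthm}

\begin{mainthm}[Coulembier, Stroi\'nski, and Zorman \cite{CSZ}, Shimizu
  and Yadav \cite{SY}]\label{thm-SY}
  Let $V$ be a simple commutative algebra with trivial twist in a
  possibly nonsemisimple modular tensor category $\cM$, with
  $\Hom(1,V)=\C$. Then its modules form a pivotal finite tensor category
  $\cM_V$. The center of $\cM_V$ is the Deligne product of $\cM$ and the
  reverse of the category of local modules, and the forgetful functor
  sends a pair $(X,N)$ to $X\otimes N$.
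\end{mainthm}

\begin{mainthm}[Shimizu \cite{Sh1,Sh2}]\label{thm-Sh}
  Let $\cC$ be a pivotal finite tensor category, and $I$ the right
  adjoint of the forgetful functor from its center. The number of simple
  objects of $\cC$ is at most $\dim\End(I(1))$. If $I(1)$ is self-dual,
  then $\cC$ is unimodular, and equality holds iff $\cC$ is semisimple.
\end{mainthm}

\begin{defn}
  Let $\cM$ be the category of $A$-modules of Theorem~\ref{thm-McRae},
  and $\cC=\cM_V$.
\end{defn}

By Lemma~\ref{lem-conformal} and \cite{HKL,CKM1}, $V$ is an algebra as
in Theorem~\ref{thm-SY}. Its local modules are the sums of the $V_g$,
and they fuse by the group law of $G$ \cite{DL}.

\begin{prop}\label{prop-near}
  $\cC$ is a fusion category on a near-group rule $G+\ell$.
\end{prop}

\begin{proof}
  Suppose every simple object of $\cC$ is local. A simple $A$-module $X$
  embeds in $X\otimes V$, so it is a subquotient of some $V_g$. The
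  exponents of $\chi_X$ then lie in $-\frac1{12}+\frac1{2n}\Z$. By
  Miyamoto's theorem~\cite{Mi}, $\chi_A(-1/\tau)$ is a polynomial in
  $\tau$ whose coefficients are $q$-series with exponents congruent
  modulo $\Z$ to those of the $\chi_X$. But in Lemma~\ref{lem-char} the
  exponent $-\frac1{12}+\frac1{3(t+1)}$ has a negative coefficient, and
  $3\nmid2n$. So $\cC$ has at least $n+1$ simple objects.

  By adjunction and Theorem~\ref{thm-SY}, $I(1)$ is the sum of the pairs
  $(V_g,V_{-g})$ over $g\in G$. It is self-dual by
  Lemma~\ref{lem-conformal}, and
  \[ \dim\End(I(1))=\sum_{g\in G}\dim\End_A(V_g)\leq n+1 \]
  by Lemma~\ref{lem-end}. By Theorem~\ref{thm-Sh}, $\cC$ is semisimple,
  with exactly one simple object $m$ besides the $V_g$. The fusion rule
  is then forced to be near-group.
\end{proof}

\begin{cor}\label{cor-rational}
  $A$ is strongly rational, and $V=A\oplus\St$ with $\St$ simple.
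\end{cor}

\begin{proof}
  The center of a fusion category is semisimple~\cite{ENO}, hence so is
  its factor $\cM$. So the second case in the proof of
  Lemma~\ref{lem-end} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
  It remains to find $\ell$. Let $d$ be the dimension of $m$ in $\cC$,
  and $s$ that of $\St$ in $\cM$. The simple currents fix $m$, so they
  have dimension $1$. As $m$ is self-dual, $\cC$ is spherical. By
  \cite{KO}, the functor $X\mapsto X\otimes V$ preserves dimensions, and
  \[ n+d^2=\dim\cC=n(1+s),\qquad\dim\cM=n(1+s)^2. \]
  By adjunction, $\St\otimes V=V\oplus km$ for some $k\in\N$. So
  $s=1+kd$ and $d^2=ns=n+knd$, giving $\ell=kn$ and
  \begin{equation}\label{eq-square}
    \Bigl(\frac{d}{1+s}\Bigr)^2=\frac{n}{k^2n+4}.
  \end{equation}
  If a simple $A$-module $X$ occurs in no $V_g$, then $X\otimes V$ is a
  multiple of $m$, so $\dim X\in\N d$.

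  By Corollary~\ref{cor-rational} and Huang's theorem~\cite{H1},
  \[ \chi_A(-1/\tau)=\pm\frac{1}{\sqrt n\,(1+s)}\sum_X\dim(X)\,\chi_X. \]
  Compare coefficients of $q^{-1/12}$, which counts vectors of weight
  $h_{-\rho}<0$. Among the summands of the $V_g$, only $\St$ has such
  vectors, and they form a line. So on the right the sum contributes
  $s+ad$ for some $a\in\N$. Put $k_0=n+3=3t^2-1$. Then
  $k_0^2n+4=27t^2(t^2-1)^2$, and by Lemma~\ref{lem-char} the coefficient
  on the left is
  \[ \frac1{2\sqrt n}-\frac1{6\sqrt3}
  \Bigl(\frac1{t-1}+\frac1t+\frac1{t+1}\Bigr)
  =\frac1{2\sqrt n}-\frac{k_0}{2\sqrt{k_0^2n+4}}. \]
  Multiplying by $2\sqrt n$ and using $2s=1+s+kd$, we get
  \[ 1-k_0\sqrt{\frac{n}{k_0^2n+4}}
  =\pm\Bigl(1+(k+2a)\frac{d}{1+s}\Bigr). \]
  The square root is irrational, since $3n$ is not a square. By
  \eqref{eq-square} the last term has rational square, so the sign is
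  $+$. Therefore
  \[ \frac{(k+2a)^2}{k^2n+4}=\frac{k_0^2}{k_0^2n+4}<\frac1n. \]
  The inequality says $a(k+a)n<1$, so $a=0$. The equality then gives
  $k=k_0$. Thus $\ell=n(n+3)$, and $G\cong\Z_n$ by
  Lemma~\ref{lem-lattice}.
\end{proof}

\end{document}
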